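# Packing Mader's $\mathcal S$-paths with $O(\sqrt n)$ Maximum Matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mader's problem asks for the greatest number of vertex-disjoint paths that each join terminals of two different colors. It contains general graph matching and Menger's problem. Both special cases have long been solvable in time $O(m\sqrt n)$. The best bounds for Mader's problem are $O(mnk)$ for $k$ terminals (Iwata and Kinoshita) and randomized $O(n^\omega)$ (Cheung, Lau and Leung).

We solve Mader's problem with $O(\sqrt n)$ maximum cardinality matchings, on graphs of $O(m)$ edges, and $O(m\sqrt n)$ further time. A different choice of parameter gives deterministic time $O(mn^{3/4})$. With the recently announced almost-linear matching algorithm the expected time is $m^{1+o(1)}\sqrt n$. For edge-disjoint $T$-paths the corresponding bounds are $\widetilde O(m^{7/4})$ and $m^{3/2+o(1)}$, improving the $O(m^2)$ bound of Iwata and Yokoi. We also find disjoint paths with the fewest edges in deterministic time $O(mn)$.

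The main difficulty is that a matching does not record the color at which a path started. We let a vertex occur once for each color, and we let a blossom contain only some occurrences of a vertex, as in Gabow's blocking algorithm for $f$-factors. The blossoms then tell us how to recolor the graph being matched.

## 1 Introduction

Let $G$ be an undirected graph with $n$ vertices and $m$ edges. Some $k$ vertices are *terminals*, partitioned into a family $\mathcal S$ of color classes. An *$\mathcal S$-path* joins terminals of different colors and has no terminal in its interior. A *packing* is a set of vertex-disjoint $\mathcal S$-paths, and $\nu$ is the greatest size of a packing.

Gallai [Ga] posed the problem of finding a maximum packing, and reduced it to matching when all colors are distinct. Mader proved a min-max formula for it [M2] and for its edge-disjoint version [M1]. Lovász [L] gave a polynomial algorithm by matroid matching. Chudnovsky, Cunningham and Geelen [CCG] gave a direct $O(n^5)$ algorithm.

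The fastest algorithms use linear matroid parity. Cheung, Lau and Leung [CLL] achieve randomized time $O(n^\omega)$, where $\omega<2.372$ is the exponent of matrix multiplication. Iwata and Kinoshita [IKi] achieve deterministic time $O(mnk)$. The recent parity algorithm of Hamada and Iwata [HI] gives $O(mn^2)$. For edge-disjoint paths between distinct terminals ($T$-paths), Iwata and Yokoi [IY] augment in linear time, for a total of $O(m^2)$. Yamaguchi [Y] finds packings of minimum total length in time $O(n^5)$. For unit lengths, Sato and Yamaguchi [SY] find the length of a shortest packing covering all terminals in randomized time $O(n^\omega)$, and the packing itself in time $O(n^{\omega+1})$.

These bounds are far from the $O(m\sqrt n)$ of matching [HK, MV]. No $o(mn)$ algorithm was known for Mader's problem on sparse graphs, and no subquadratic one for $T$-paths. We give both, by reducing the problem to a short sequence of cardinality matchings.

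| Problem | Previous | Here, deterministic | Here, using [O] |
|---|---|---|---|
| maximum packing | $O(mnk)$; randomized $O(n^\omega)$ | $O(m\min\{\nu+1,\,n^{3/4}\})$ | $m^{1+o(1)}\sqrt n$ |
| edge-disjoint $T$-paths | $O(m^2)$ | $\widetilde O(m^{7/4})$ | $m^{3/2+o(1)}$ |
| shortest packing, unit lengths | $O(n^5)$; randomized $O(n^{\omega+1})$ | $O(mn)$ | |

The last column gives expected times. It relies on the randomized $m^{1+o(1)}$ matching algorithm of the preprint [O], and nothing else in the paper does. Our deterministic bound remains a factor $n^{1/4}$ above that of [MV], and [CLL] remains faster on the densest graphs.

Our construction resembles Gabow's algorithm for blocking trails [G21]. There a vertex can occur many times in the search structure, and a blossom contracts some occurrences while others stay outside. The search creates occurrences as it needs them, and its final labels are checked against a min-max formula. Our occurrences stand for colors. Each vertex has a *core*, and a *port* for each color. A blossom may contain a port without the core, or the core without the port.

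Two difficulties arise. First, the port used by an edge depends on the color that edge carries, which is unknown. We guess the colors. Every guess gives a matching problem that is a relaxation of Mader's problem. We solve it by a primal-dual method and correct the guess as blossoms form and dissolve. Edges have positive cost, so an edge can be used only after one of its ends has entered a blossom, and that blossom supplies its color.

Second, the primal-dual method finds the last few paths slowly. We finish with a separate search that enlarges any nonmaximum packing in linear time.

Several other ingredients have precedents. The cores are Gallai's doubled vertices [Ga], and gadgets like our ports appear in [Sz, BK]. The colors play the role of the branches of the star-shaped duals of Karzanov [K] and Hirai and Pap [HP]. Iwata and Kobayashi [IKo] also alternate between solving and modifying a matching relaxation, for weighted matroid parity. Using one cardinality matching per unit dual adjustment is standard for weighted matching [G85, P], and the balance giving $n^{3/4}$ is that of [G85]. Linear-time augmentation was known for edge-disjoint paths [IY] and for half-integral packings [IYY].

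Section 2 defines the relaxation and its blossoms. Section 3 states the primal-dual algorithm, and Section 4 proves that it maintains its invariants. Section 5 gives the augmenting search and concludes with the main result, Theorem 5.3.

**Terminology and conventions.** $G=(V,E)$ is simple and has no isolated vertices. Each edge has a positive integer length $\ell(e)$, equal to 1 unless stated otherwise.

We attach a new pendant vertex to each terminal, by an edge of length 0, and move the color to it. From now on *terminal* means one of these new vertices. They form the set $T$, disjoint from $V$. A path joining two of them with different colors contains an original $\mathcal S$-path, so neither $\nu$ nor the optimum lengths change.

Auxiliary graphs have *nodes*. An edge is *inside* a set if both its ends belong to the set. A matching is *near-perfect* on $B$ if it has $(|B|-1)/2$ edges inside $B$. A graph is *factor-critical* if deleting any one node leaves a graph with a perfect matching.

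We use Edmonds' search [E; S, Ch. 24]. It roots a tree at every free node. A *grow step* extends a tree from an outer node by an inner node and its outer mate. A *blossom step* contracts an odd cycle and makes all its nodes outer. We call the contracted sets *search blossoms*. An *outer component* is a maximal search blossom, or an outer node that lies in none.

When the search augments, cycles are expanded in reverse order of creation. In each cycle all members but one are paired along cycle edges. If the search halts without augmenting, the matching is maximum and the following hold.

- **(E1)** Every neighbor of an outer node is inner or lies in the same outer component.
- **(E2)** The parent and the mate of an inner node lie in different outer components. The number of outer components minus the number of inner nodes is the number of free nodes.
- **(E3)** The outer components and the set of inner nodes depend only on the graph. Each outer component is factor-critical, and every maximum matching is near-perfect on it.

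The search takes linear time using incremental-tree set union [GT85], even if edges and matched pairs of new nodes are supplied as it runs.

## 2 Blossoms in $K$

### Definition of the Graph $K$

Let $\chi$ assign a color to each edge of $E$. The weighted graph $K=K(\chi)$ is built as follows.

- A vertex $v\in V$ has two *cores* $v_1,v_2$, joined by an *idle edge*.
- For each color $a$, $v$ has a *port* $p_a(v)$ and a *gate* $q_a(v)$, both said to have color $a$. A *port edge* joins them. *Gate edges* join $q_a(v)$ to $v_1$ and $v_2$.
- A terminal of color $a$ with neighbor $v$ is a single node, joined to $p_a(v)$.
- An edge $e=uv$ with $\chi(e)=a$ has *links from $u$ to $v$*, namely $u_ip_a(v)$ for $i=1,2$. Symmetrically it has links from $v$ to $u$.

Each link of $e$ has weight $-4\ell(e)$. All other edges have weight 0. We write $\mathrm{wt}$ for weight.

A matching $M$ is *full* if it covers every node except possibly some terminals. Let $\pi(M)$ be half the number of terminals it covers. A matched link from $u$, of color $a$, is *sound* if the other core of $u$ is matched to $q_a(u)$. In words, $u$ passes on a color that it has received.

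**Lemma 2.1.** *Let $\chi$ be arbitrary.*

*(i) A packing of $j$ paths and length $L$ gives a full matching $M$ with $\pi(M)=j$ and weight $-4L$.*

*(ii) A full matching $M$ whose links are all sound gives a packing of $\pi(M)$ paths and length at most $-\mathrm{wt}(M)/4$.*

**Proof:** (i) Give each terminal's edge the color of that terminal. Every path of the packing has a vertex whose two edges differ in color. Direct the path toward that vertex. Match each directed edge as a link or terminal edge, and match the gate of each port so used to a core. This is possible because the one vertex entered twice is entered at different ports. Complete the matching with idle edges and port edges.

(ii) A core not on a matched idle edge is matched by an outgoing link, or to a gate whose port is matched by an incoming link or terminal edge. So the links and terminal edges of $M$ give each vertex degree 0 or 2. They form cycles and $\pi(M)$ paths between terminals.

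Both end edges of such a path point inward. By soundness no vertex has two outgoing links. So exactly one vertex of the path has two incoming edges, and these have different colors. Soundness carries these two colors back to the terminals. $\Box$

An unsound link can be *reversed*. Suppose $u_ip_a(v)$ is unsound. Then the matching contains the three edges on the left below, for some $j$, and we replace them by those on the right:

$$u_ip_a(v),\ \ q_a(v)v_j,\ \ p_a(u)q_a(u)\quad\longrightarrow\quad v_jp_a(u),\ \ q_a(u)u_i,\ \ p_a(v)q_a(v).$$

Reversal changes neither the weight nor the set of covered nodes.

### Definition of Blossom

We maintain an integer $\lambda\ge0$, an integer $y(x)$ for each node, and a laminar family of odd node sets called *blossoms*. Each blossom $B$ has a positive even value $z(B)$. The *children* of $B$ are its maximal proper subblossoms and its remaining nodes.

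For an edge $f=xx'$ let $z(f)$ be the total value of the blossoms that $f$ is inside. The *slack* of $f$ is
$$s(f)=y(x)+y(x')+z(f)-\mathrm{wt}(f),$$
and $f$ is *tight* if $s(f)=0$. If no slack is negative, every matching $N$ satisfies

$$\mathrm{wt}(N)\le\sum_{x\text{ covered by }N}y(x)+\sum_B z(B)\,\frac{|B|-1}{2}.\tag{2.1}$$

Call $N$ *exact* if equality holds. Equivalently, its edges are tight and it is near-perfect on every blossom. We will often use the following consequence.

$(*)$ A matching with the same weight and the same covered nodes as an exact matching is exact.

A vertex $v$ is *frozen* if a blossom contains its cores. Then $B_v$ denotes the smallest such blossom. The algorithm maintains a matching $M$ and five invariants. Here are the first four.

- **(I1)** No slack is negative, and $y(t)\ge-\lambda$ for every terminal $t$.
- **(I2)** $M$ is full and exact, and $y(t)=-\lambda$ for every free terminal $t$.
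- **(I3)** In each blossom, the tight edges between different children form a factor-critical graph on the children. There are at least three children.
- **(I4)** The cores of $v$ lie in the same blossoms and have the same value, written $y(v)$. Every gate edge is tight. If $v$ is frozen and $q_a(v)\notin B_v$, the port edge at $q_a(v)$ is tight.

Add $\lambda$ to both sides of (2.1) for each covered terminal. Then (I1) and (I2) show that every full matching $N$ satisfies

$$\mathrm{wt}(N)+2\lambda\,\pi(N)\le \mathrm{wt}(M)+2\lambda\,\pi(M).\tag{2.2}$$

In a factor-critical graph on at least three nodes, every node has two distinct neighbors. So no blossom contains a terminal, and exactly one edge of $M$ leaves each blossom.

A *matching of $B$ based at $x$* consists of tight edges inside $B$, covers $B-x$, and is near-perfect on every subblossom. By (I3) and induction, one exists for every $x\in B$.

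A frozen vertex $v$ *offers* color $a$ if some matching of $B_v$ based at $v_1$ contains $v_2q_a(v)$. The two cores are interchangeable here. The last invariant ties the coloring to the blossoms.

- **(I5)** Each frozen vertex $v$ has a recorded color $\mathrm{col}(v)$ that it offers. Each edge $e\in E$ with a frozen end has an *owner*. This is a frozen end $w$ that offers $\chi(e)$, such that no tight link of $e$ is inside $B_w$.

**Lemma 2.2.** *Assume (I1)–(I4), and let $p=p_a(v)$, $q=q_a(v)$.*

*(i) $y(v)+z(v_1v_2)\ge0$. In particular $y(v)\ge0$ if $v$ is not frozen.*

*(ii) A blossom containing $q$ contains the cores of $v$. If $q\notin B_v$ it also contains $p$.*

*(iii) $y(p)\ge y(v)$. If $v$ is frozen and $y(p)>y(v)$, then $v$ offers $a$ and no other color.*

**Proof:** (i) The idle edge gives $2y(v)+z(v_1v_2)\ge0$.

(ii) Let $B$ be the smallest blossom containing $q$. Then $q$ has neighbors in two different children of $B$, and its only neighbors are $p,v_1,v_2$. So $B$ contains a core, and hence contains $B_v$. If $B\ne B_v$ the cores lie in one child, so $p\in B$.

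(iii) The gate edges are tight, so (ii) gives
$$y(p)-y(v)=s(pq)+\sum_{B:\ q\in B,\ p\notin B}z(B)\ \ge 0.$$
Let $v$ be frozen. If $q\notin B_v$, both terms vanish by (I4) and (ii). They also vanish if $pq$ is a tight edge inside $B_v$. So $y(p)>y(v)$ implies that $q\in B_v$, and that the only tight edges at $q$ inside $B_v$ are its gate edges. Every matching of $B_v$ based at $v_1$ then contains $v_2q$. $\Box$

For $e=uv$ define $\tau(e)=y(u)+y(v)+4\ell(e)$. A link $f$ from $u$ to $v$, of any color $a$, has

$$s(f)=\tau(e)+\big(y(p_a(v))-y(v)\big)+z(f)\ \ge\ \tau(e)+z(f).\tag{2.3}$$

If neither end of $e$ is frozen then $\tau(e)\ge4$. So every matched link belongs to an edge with an owner, which we also call the owner of the link.

### Eliminating Unsound Links

Let $f\in M$ be an unsound link of color $a$ with owner $w$. To *repair* $f$, first reverse it if it is directed to $w$. Then rematch $B_w$ by a matching that shows $w$ offers $a$.

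**Lemma 2.3.** *Assume (I1)–(I5). The link $f$ is the edge of $M$ that leaves $B_w$. The repair is well defined, preserves the invariants, $\mathrm{wt}(M)$ and $\pi(M)$, and makes the link sound. Any unsound link of the new matching was already an unsound link of $M$, or has an owner $w'$ with $B_{w'}\subsetneq B_w$.*

**Proof:** By $(*)$, reversing $f$ gives an exact matching. So both directions of the link are tight, and by (I5) neither is inside $B_w$.

Let $N$ be whichever of the two matchings has the link directed from $w$. That link leaves $B_w$ at a core, so $N$ matches all other nodes of $B_w$ inside $B_w$. Thus $B_w$ can be rematched as described, and the result is exact.

The gate $q_a(w)$ lies in $B_w$, since $w$ offers $a$. In $N$ it is matched to $p_a(w)$. Hence $p_a(w)\in B_w$, and $f$ has exactly one end in $B_w$ whichever way it is directed.

Now let $f'$ be an unsound link of the new matching, directed from $x$. Suppose the cores of $x$ are not in $B_w$. Then neither are its gates, and $f'\in M$. The repair unmatches gate edges only inside $B_w$. So $f'$ was unsound in $M$.

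Otherwise $f'$ is inside $B_w$. By the first assertion, applied to the new matching, $f'$ has exactly one end in $B_{w'}$. Laminarity gives $B_{w'}\subsetneq B_w$. $\Box$

## 3 The packing algorithm

Initially $\lambda=0$, $y\equiv0$, there are no blossoms, and $\chi$ is arbitrary. $M$ consists of the idle edges and the port edges. The invariants clearly hold. The algorithm then repeats the following *phase*.

> **Step 1 (augment).** Let $H$ be the graph of tight edges with every maximal blossom contracted. Augment $M$ to a maximum matching of $H$, and rematch the blossoms accordingly.
>
> **Step 2 (repair).** For each maximal blossom $B$, repair the matched edge leaving $B$ if it is an unsound link whose owner $w$ has $B_w=B$.
>
> **Step 3 (search).** Run Edmonds' search on $H$. Each outer component with more than one node of $H$ becomes a blossom, for the moment with $z=0$. Every node of $K$ is now outer, inner or unlabelled. Choose $\mathrm{col}(v)$ for each newly frozen $v$ by Lemma 4.2.
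>
> **Step 4 (extend labels).** Suppose an unlabelled gate $q_a(v)$ lies in no blossom, and either the cores of $v$ are inner, or $v$ is frozen and $p_a(v)$ is inner. Label the gate outer. Label its mate inner, together with any maximal blossom containing the mate. Repeat while possible.
>
> **Step 5 (adjust).** Increase $\lambda$ by 1. Decrease $y$ by 1 on outer nodes and increase it by 1 on inner nodes. Increase $z$ by 2 on maximal outer blossoms and decrease it by 2 on maximal inner blossoms. Delete the blossoms with $z=0$.
>
> **Step 6 (recolor).** Consider each edge $e=uw$ that has a frozen end $u$ but no frozen owner. Make $u$ its owner. If $\tau(e)<0$, or a link from $u$ to $w$ is matched, keep $\chi(e)$. Otherwise set $\chi(e)=\mathrm{col}(u)$. If this changes the color from $a$ to $b$ while a link $w_ip_a(u)$ is matched, make the exchange
> $$w_ip_a(u),\ \ q_a(u)u_j,\ \ p_b(w)q_b(w)\quad\longrightarrow\quad u_jp_b(w),\ \ q_b(w)w_i,\ \ p_a(u)q_a(u).\tag{3.1}$$

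After the last phase we *extract* a packing. Visit all blossoms, each before its subblossoms, and treat each as in Step 2. By Lemma 2.3 all links end up sound, so Lemma 2.1(ii) applies.

Three points of implementation need comment.

*The size of $K$.* Call a port *bare* if its only edge is its port edge. A bare port lies in no blossom and is matched to its gate. If that gate is in a blossom, Lemma 2.2(iii) and its proof show that its color is the only one its vertex offers. This happens at most once per vertex.

Every other bare port of $v$ has $y(p)=-y(q)=y(v)$. Such a pair is on no augmenting path, enters no search blossom, and does not affect the labels of other nodes. We store it only when Step 6 gives it a link. So the stored graph has size $O(m)$.

*Step 1.* Given any maximum matching of $H$, we augment along the augmenting paths in its symmetric difference with $M$. Thus one call to a cardinality matching algorithm suffices.

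*Rematching.* Nearest common ancestors [HT] assign each edge to the smallest blossom it is inside. The current matching is near-perfect on the children of each blossom, so one search changes the unmatched child to any other. Working downward, we can therefore rebase a blossom in time linear in the subgraph it induces.

To realize a color $a$ offered by $w$, we need a perfect matching of the children of $B_w$ other than $w_1,w_2,q_a(w)$. This takes at most two augmentations, after which the children are rebased. So a repair also takes time linear in the subgraph induced by $B_w$.

## 4 Valid dual structure

This section proves that a phase preserves (I1)–(I5). Steps 1 and 2 change only $M$. They preserve the invariants by (I3) and Lemma 2.3. That lemma also gives the following property, which lasts until Step 6 changes $M$.

$(\dagger)$ After Step 2, a matched link is sound if its owner $w$ had $B_w$ maximal at the start of the phase.

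**Lemma 4.1.** *(I1)–(I4) hold after Step 5.*

**Proof:** First consider a vertex $v$ that is not frozen before Step 3. Exchanging its cores is an automorphism of $H$. By (E3) the cores get the same label. If they are in different outer components, the automorphism exchanges these components and fixes all other nodes, so both components are single nodes. Step 4 labels a core only as part of a blossom. Thus the two cores always get the same label and lie in the same blossoms. The new blossoms satisfy (I3) by (E3).

Contract the maximal blossoms. After Step 3 the labels have these properties:

- Free terminals are outer.
- A matched edge joins an outer node to an inner node, or joins two unlabelled nodes.
- A tight edge with an outer end has an inner end.
- Every labelled node is connected to a free terminal by tight edges.

Step 4 preserves all four. Indeed the mate of the gate is unlabelled. So it is the port if the cores are inner, and it is a core of a frozen vertex if the port is inner. In either case all three neighbors of the gate end up inner.

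Weights and $z$ values are even, so every labelled node has $y\equiv\lambda\pmod 2$. An edge joining two outer nodes of the contracted graph therefore has slack at least 2. An edge from an outer node to an unlabelled node has slack at least 1. Slacks inside blossoms do not change in Step 5, and inner blossoms start with $z\ge2$. So Step 5 preserves (I1)–(I3).

It remains to check the tight edges required by (I4). Let $q$ be a gate of $v$. If $q$ is in a blossom after Step 3, the argument of Lemma 2.2(ii) shows that the required edges at $q$ are inside that blossom. They stay tight. Otherwise there are three cases.

**Case** *$q$ is inner*: Its parent and mate lie in different outer components. One of them is a core, so the cores are outer. If $v$ is frozen after Step 3 the other is the port, so the port is outer and the port edge is tight. All required edges are tight after Step 5. This case includes every newly frozen $v$, by (E1).

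**Case** *$q$ is outer*: The required edges are tight, so they lead to inner nodes and stay tight.

**Case** *$q$ is unlabelled*: The required edges do not lead to outer nodes, since they are tight. They do not lead to inner nodes, since Step 4 has ended. So they stay tight. $\Box$

Next we find a color for each newly frozen vertex. One blossom can freeze many vertices, so we cannot afford a separate search for each.

**Lemma 4.2.** *Each vertex frozen in Step 3 offers a color. One such color for every such vertex can be found in total time $O(m)$.*

**Proof:** We use the duals from before Step 5. Take an even alternating path in $H$ from a free terminal to a core of $v$, say $v_1$. Exchange its edges and rematch the old blossoms. This gives an exact matching $N$ that covers every nonterminal node but $v_1$. The mate $x$ of $v_2$ in $N$ is a gate or a port.

**Claim:** *$v$ offers the color of $x$.*

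Let that color be $a$. If $x$ is a port then $v_2x$ is a link, and $q_a(v)$ is matched to $p_a(v)$. Reverse the link, which keeps $N$ exact by $(*)$. In either case we now have $v_2q_a(v)\in N$. Since $N$ is exact it induces a matching of $H$. That matching misses as many nodes as $M$, so it is maximum. By (E3), $N$ is near-perfect on the new blossom $B_v$. Its restriction to $B_v$ proves the claim.

It remains to identify $x$ for one such path. Order the search so that when a core becomes inner by an edge from a node $r$, the edge from $r$ to the other core is scanned next. Consider the first core of $v$ to be reached.

**Case** *it is reached as an outer node*: Call it $v_1$. Its search path avoids $v_2$, so $x$ is the mate of $v_2$ in $M$.

**Case** *it is reached as an inner node from $r$, and $v_1v_2\in M$*: Call it $v_2$. The search path to $v_1$ ends with $r,v_2,v_1$, so $x=r$.

**Case** *it is reached as an inner node from $r$, and $v_1v_2\notin M$*: Both cores become inner children of $r$. Take the first blossom step that absorbs one of them, say $v_1$. If it also absorbs $v_2$, the path around the cycle to $v_1$ uses the edge $rv_2$, so $x=r$. Otherwise $v_2$ is neither in the new search blossom nor an ancestor of it. Then the path to $v_1$ avoids $v_2$, and $x$ is its mate in $M$.

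Each case takes constant time per vertex. $\Box$

**Lemma 4.3.** *Step 6 is well defined, and (I1)–(I5) hold after it.*

**Proof:** For an edge $e=uw$ treated in Step 6 we show two things.

(a) $u$ qualifies as the owner of $e$.

(b) If $e$ is recolored, none of its old or new links has negative slack or is a tight edge inside a blossom.

Lemma 2.2 and (2.3) are available by Lemma 4.1.

**Case** *$e$ had no owner at the start of the phase*: Neither end was frozen then. So now $y(u),y(w)\ge-1$, and $\tau(e)\ge2$. By (2.3) links of $e$ of every color have positive slack. None is matched, $e$ gets the color $\mathrm{col}(u)$, and (a) and (b) hold.

**Case** *$w$ owned $e$, and Step 5 deleted $B_w$*: Now $w$ is not frozen, so $y(w)\ge0$ and no link from $w$ is inside a blossom. A link from $u$ to a port $p$ of $w$, if inside $B_u$, has slack
$$y(u)+z(u_1u_2)+y(p)+4\ell(e)>0$$
by Lemma 2.2(i) and (iii). So for (a) we need only check that $u$ offers the final color. Let $a$ be the old color.

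Suppose $\tau(e)<0$. The links from $w$ to $u$ have nonnegative slack, so (2.3) gives $y(p_a(u))>y(u)$. By Lemma 2.2(iii), $u$ offers $a$.

Suppose a link from $u$ to $w$ is matched. At the start of Step 6 it is sound, by $(\dagger)$. It is tight, so it leaves $B_u$. The restriction of $M$ to $B_u$ at that moment shows that $u$ offers $a$.

Otherwise $\tau(e)\ge0$ and the new color is $\mathrm{col}(u)$. So (a) holds, and (2.3) gives (b). This finishes the second case.

By (b), recoloring preserves (I1) and does not change the tight edges inside any blossom. So it preserves (I3), (I4) and the colors each vertex offers. Step 5 does not change those tight edges either, so owners that remain frozen remain valid. With (a) and Lemma 4.2 this gives (I5).

Finally consider an exchange (3.1). The link $w_ip_a(u)$ is sound at the start of Step 6, by $(\dagger)$. So the other core of $w$ is matched to $q_a(w)$, and $p_b(w)q_b(w)\in M$.

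No other exchange alters the nodes of $w$. It would need $w$ to be frozen, or to have a second matched outgoing link. Also $q_a(u)$ is matched to a core, because $p_a(u)$ is matched by the link. So the exchange can be made.

The final matching has the same weight and covered nodes as before, and the duals are unchanged. Thus (2.1) holds with equality in the new graph, which gives (I2). $\Box$

**Proposition 4.4.** *For $\Lambda\ge1$, running $\Lambda$ phases and the extraction takes $\Lambda$ maximum matching computations on graphs of size $O(m)$, and $O(m\Lambda)$ further time. If some packing has $j$ paths and length $L$, the extracted packing has at least $j-2L/\Lambda$ paths.*

**Remark:** For unit lengths the extracted packing is within $2n/\Lambda$ of maximum.

**Proof:** Apart from the matching call, a phase takes time $O(m)$. For Step 2 this uses the disjointness of the maximal blossoms. Each phase adds at most one level to the laminar family, so the extraction takes time $O(m\Lambda)$.

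Apply (2.2) to the matching of Lemma 2.1(i). Since $\mathrm{wt}(M)\le0$, we get $2\Lambda(j-\pi(M))\le4L$. $\Box$

## 5 Maximum packing

We now show how to enlarge a given packing $\mathcal P$, or prove it maximum, in time $O(m)$. This section uses no duals. It builds an unweighted graph $F$ with a matching $M$ while Edmonds' search runs on them. Nothing is ever removed from $F$ or $M$.

### 5.1 Search structure

The search colors vertices as it meets them. Terminals are colored from the start. A colored vertex $v$ has an *in-node* $v^-$ and an *out-node* $v^+$. These are joined by an edge unless $v$ is a junction, as defined below. A terminal has only an out-node. The free nodes are the terminals missed by $\mathcal P$.

Whenever two adjacent vertices $u,v$ are both colored, $F$ gets the following edges, unless they are already present or an end does not exist:

$$u^+v^+\ \text{ if the colors differ},\qquad u^+v^-\text{ and }u^-v^+\ \text{ if the colors agree}.\tag{5.1}$$

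A path of $\mathcal P$ with end colors $a,b$ consists of a prefix colored $a$, an uncolored *middle*, and a suffix colored $b$. Initially the prefix and suffix are just the terminals. The whole middle is represented by two nodes, the *ports* $p_a$ and $p_b$, which belong to its first and last vertices. Going inward from either terminal, each out-node is matched to the in-node of the next vertex. The last out-node is matched to the port of its color.

To *trim* the $a$ side at a middle vertex $v$, give color $a$ to the middle vertices before $v$. If there are any, the old $p_a$ becomes the in-node of the first. Their other nodes, and a new port $p_a$ for $v$, are created and matched in the same pattern. These new nodes form an alternating path that starts at the new port.

Whenever the search has no step left, we apply one of the rules below. In Rules 1–3, $u$ has color $a$, $u^+$ is outer, and $v$ is an uncolored neighbor of $u$. Call $u$ *wild* if $u^-$ exists and is outer. By (E1), $u^-$ and $u^+$ then lie in the same outer component.

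> **Rule 1.** *$v$ is on no path of $\mathcal P$.* Give $v$ color $a$ and match $v^-v^+$.
>
> **Rule 2.** *$v$ is in a middle that has a port of color $a$.* Trim that side at $v$ and add the edge $u^+p_a$. This is done once for each edge $uv$.
>
> **Rule 3.** *$v$ is in a middle, and either the middle has no port of color $a$, or $u$ is wild and Rule 2 has been applied to $uv$.* Trim both sides at $v$. Now $v$ ceases to be a middle and becomes a *junction*. It gets a third port $r$, of color $a$, and a *center* $o$ that is adjacent to all three ports and matched to $r$. Add the edge $u^+r$. In the second alternative call the junction *special*, and record the current outer component $B(v)$ of $u^+$.
>
> **Rule 4.** *A port $p_a$ of a middle is outer.* Give the whole middle the color $b$ of its other port. $p_a$ becomes the out-node of its vertex, and $p_b$ becomes the in-node of its vertex. The other nodes are new, and are matched so as to continue the $b$ side of the path.
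>
> **Rule 5.** *The center $o$ of an uncolored junction $v$ is in a search blossom.* The first contracted cycle through $o$ uses the edges from $o$ to two ports. The remaining port becomes $v^-$ and gives $v$ its color. One of the two, other than $r$, becomes $v^+$.

The nodes created by a rule enter the search forest at once, by grow steps. These start from $u^+$ in Rules 1–3 and from $p_a$ in Rule 4, and follow the new alternating paths. Hence every center, and the out-node of every colored nonterminal, is outer.

In a special junction, $r$ never becomes $v^-$. For otherwise the cycle of Rule 5 uses both unmatched edges at $o$. Then $o$ is its base and $p_a$ descends from $o$. But $p_a$ was reached before $o$ was created, because of Rule 2. So the only edges at $r$ are $ro$ and $ru^+$.

Each vertex is colored at most once, and each edge causes $O(1)$ rule applications. An edge is examined when an end is colored, when the out-node of an end becomes outer, and when an end becomes wild. So $F$ has size $O(m)$ and the search takes time $O(m)$.

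**Lemma 5.1.** *If the search finds an augmenting path, a packing of $|\mathcal P|+1$ paths can be found in time $O(m)$.*

**Proof:** Augment, expanding cycles in reverse order of creation, with one modification. Consider a special junction $v$ with ports $p_a,p_b,r$. Its center is newer than $B(v)$. So when $B(v)$ is about to be expanded, the mate of $o$ is known.

If that mate is $p_b$, then $ru^+$ is the matched edge leaving $B(v)$. In that case *move* this edge to $ru^-$ before expanding. This is legitimate because $u^-\in B(v)$. After all expansions, color each remaining middle as in Rule 4.

The matched edges between nodes of different vertices represent edges of the given graph. They give each nonterminal degree 0 or 2. So they form cycles and $|\mathcal P|+1$ disjoint paths between terminals. We must show that the ends of each path differ in color.

Mark the ends of these matched edges. An out-node of color $c$ is marked $+c$. An in-node or junction port of color $c$ is marked $-c$. There are two provisos. A junction port that became $v^+$ counts as an out-node only if its matched edge was added after Rule 5 colored $v$. A port $r$ whose edge was moved is marked $+a$.

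By (5.1) and the rules, each edge has marks $\{+c,-c\}$, or $\{+c,+c'\}$ with $c\ne c'$.

**Claim:** *Each vertex of degree 2 has marks $\{-c,+c\}$, or $\{-c,-c'\}$ with $c\ne c'$.*

This is clear except at a junction $v$. Suppose $v^+$ counts as an out-node. Its matched edge is newer than the cycle of Rule 5, so the member of that cycle containing $v^+$ is the unpaired one. Thus $o$ is matched to the other port on the cycle. The two marked nodes are $v^-$ and $v^+$, as required.

Otherwise the marked nodes are two ports. Their colors differ unless they are $p_a$ and $r$ in a special junction. In that case the edge at $r$ was moved, and the marks are $\{-a,+a\}$. This proves the claim.

Now follow a path from a terminal of color $c$. The marks alternate $+c,-c,\dots$ until the path meets an edge marked $\{+c,+c'\}$ or a vertex marked $\{-c,-c'\}$. It must meet one, because it ends at a terminal, whose mark is positive. From there on every vertex is entered at $+c'$ and left at $-c'$. So the last terminal has color $c'\ne c$. $\Box$

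### 5.2 Min-max relation

We use only the easy direction of Mader's formula [M2], in the following form. Delete a set $X\subseteq V\cup T$ and partition the remaining vertices into *parts*. Designate some of them as *border* vertices, each with a color. Every remaining terminal must be a border vertex with its own color. Suppose that

$$\text{every edge between different parts joins two border vertices of the same color.}\tag{5.2}$$

If part $i$ has $b_i$ border vertices, then

$$\nu\le|X|+\sum_i\lfloor b_i/2\rfloor.\tag{5.3}$$

To see this, take an $\mathcal S$-path that avoids $X$. Some two successive border vertices on it differ in color. By (5.2) the subpath between them stays in one part. So every path uses a vertex of $X$ or two border vertices of one part.

**Lemma 5.2.** *If the search halts with no augmenting path and no applicable rule, then $\mathcal P$ is maximum.*

**Proof:** No port of a middle is outer, by Rule 4. The center of an uncolored junction is an outer component by itself, by Rule 5, so its three ports are inner. The in-node of a colored vertex has an outer neighbor, so it is inner unless the vertex is wild.

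Let $X$ consist of the uncolored junctions, the one-vertex middles with both ports inner, and any terminals whose node is inner. Each outer component $B$, other than the center of an uncolored junction, gives a part $U_B=\{u:u^+\in B\}$. One more part holds all remaining vertices.

The border vertices are the following vertices outside $X$:

- the terminals;
- the colored vertices whose in-node is inner;
- the middle vertices that have an inner port, with the color of that port.

We verify (5.2). An edge $uv$ between different parts has an end $u$ in some $U_B$.

**Case** *$v$ is colored*: The node $v^+$ is neither inner nor in $B$, so by (E1) it has no neighbor in $B$. By (5.1) the two colors agree and $u$ is not wild. If $v$ were wild, the edge $u^+v^-$ would join different outer components. So both are border vertices.

**Case** *$v$ is uncolored*: By Rule 1, $v$ is in a middle. By Rules 2 and 3, $u$ is not wild, and $v$ has a port of the color of $u$ that is adjacent to $u^+$. That port is inner. Again both are border vertices of the same color.

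Each part $U_B$ has an odd number of border vertices. Indeed $|B|$ is odd and all its nodes belong to vertices of $U_B$. A border vertex contributes one node, or three if it is a junction. A wild vertex contributes two or four.

Let $\beta$ be the number of parts $U_B$, and $b$ the total number of border vertices. Then (5.3) gives
$$\nu\le|X|+(b-\beta)/2.$$

Let $J$ be the number of uncolored junctions. Add the number of inner nodes to $|T|$. A border vertex contributes 1 to this sum, an uncolored junction 3, and every other vertex of $X$ contributes 2. So there are $b+2|X|+J-|T|$ inner nodes. There are $\beta+J$ outer components and $|T|-2|\mathcal P|$ free nodes. By (E2),
$$|\mathcal P|=|X|+(b-\beta)/2.$$
Hence $|\mathcal P|=\nu$. $\Box$

Run $\Lambda$ phases with unit lengths and extract a packing. By Proposition 4.4 at most $2n/\Lambda$ paths are missing. Lemmas 5.1 and 5.2 supply them and certify the result. This proves the main theorem.

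**Theorem 5.3.** *For every integer $\Lambda\ge1$, a maximum packing of $\mathcal S$-paths can be found with $\Lambda$ maximum cardinality matching computations on graphs of size $O(m)$, and $O(m\Lambda+mn/\Lambda)$ further deterministic time.* $\Box$

**Deterministic time bound.** Lemmas 5.1 and 5.2 alone give time $O(m(\nu+1))$.

For the bound $O(mn^{3/4})$, implement Step 1 with blocking sets. A maximal set of disjoint shortest augmenting paths can be found in linear time [MV, GT91, G17], and augmenting along it increases the shortest augmenting path length [HK].

Deleting the cores from $K$ leaves components that are paths of at most three nodes. So every blossom contains a core, and any four consecutive nodes on a path of $H$ include a core or a blossom. $H$ has at most $2n$ such nodes. After $\lceil\sqrt n\rceil$ blocking sets, therefore, only $O(\sqrt n)$ disjoint augmenting paths can remain. So Step 1 takes time $O(m\sqrt n)$. Taking $\Lambda=\lceil n^{1/4}\rceil$ gives total time $O(mn^{3/4})$.

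**Randomized time bound.** The preprint [O] states that a maximum matching of a simple graph with $n$ vertices and $m$ edges can be found in time $(n+m)^{1+o(1)}$, with probability at least $2/3$. One Edmonds search checks the answer, so we can repeat a call until it succeeds. Given that result, $\Lambda=\lceil\sqrt n\rceil$ yields a maximum packing in expected time $m^{1+o(1)}\sqrt n$.

**Edge-disjoint $T$-paths.** Consider a multigraph with $m$ edges and a set of terminals. For $d$ a power of 2, the Beneš network [B] has $d$ inputs, $d$ outputs and size $O(d\log 2d)$. It routes every bijection from inputs to outputs on vertex-disjoint paths.

Create a vertex $x_e$ for each edge $e$. Replace each nonterminal $v$ by the smallest such network with at least $\deg(v)$ inputs. For each edge $e$ at $v$, join $x_e$ to its own input and its own output. For each edge $e$ at a terminal $t$, join $x_e$ to a new terminal of color $t$.

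Edge-disjoint $T$-paths give an equal number of vertex-disjoint $\mathcal S$-paths, by routing their transitions through the networks. Conversely, the vertices $x_e$ on an $\mathcal S$-path give a connected set of edges that meets two terminals, and so contains a $T$-path.

The new graph has size $O(m\log m)$. So a maximum set of edge-disjoint $T$-paths is found in deterministic time $O((m\log m)^{7/4})$, or in expected time $m^{3/2+o(1)}$ using [O].

**Shortest packings.** Let $1\le j\le\nu$, and let $L$ be the least length of a packing of $j$ paths. Run the phases with the given lengths, finding augmenting paths one at a time, and stop as soon as $\pi(M)=j$.

While $\pi(M)<j$, (2.2) gives $\lambda\le2L$. When we stop, (2.2) gives $\mathrm{wt}(M)\ge-4L$. By Lemma 2.1(ii) the extracted packing has $j$ paths and length $L$. Since $j\le L$ the time is $O(mL)$, which is $O(mn)$ for unit lengths.
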